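# Noncompactness for the CR Yamabe problem in all dimensions at least 27

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge13$ we construct smooth strongly convex domains in $\mathbb C^{n+1}$, arbitrarily close to the ball, whose boundaries are not CR equivalent to the sphere and carry a noncompact set of contact forms of Webster curvature $n(n+1)$. Even the volumes of these forms are unbounded. So the CR analogue of Schoen's compactness conjecture fails for embeddable CR manifolds in every dimension $2n+1\ge27$.

## 1. Introduction

Let $(M,H,J)$ be a closed strictly pseudoconvex CR manifold of dimension $2n+1$ with contact form $\theta$. Put $m=1+2/n$ and $c=n(n+1)$. The form $u^{2/n}\theta$ has Webster curvature $c$ exactly when
$$(2+\tfrac2n)\Delta_bu+Ru=c\,u^{m},\qquad u>0. \tag{1}$$
If the CR Yamabe constant is positive, a solution exists, by Jerison–Lee [JL1, JL3], Gamara [G] and Gamara–Yacoub [GY]. The compactness problem asks whether the set of solutions is compact when $M$ is not the standard sphere.

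**Known results.** In Riemannian geometry compactness holds up to dimension 24 (Khuri–Marques–Schoen [KMS]) and fails from dimension 25 on (Brendle [B], Brendle–Marques [BM]). Gong and Li [GL] found examples with unbounded volume. The best CR results are the following.

* Afeltra [A1] proved compactness in dimension 3 when the pseudohermitian mass is positive everywhere. This covers every embeddable 3-manifold of positive Yamabe constant other than the sphere.
* Afeltra, Ho and Pinamonti [AHP] proved compactness in dimension 5 under a positive mass hypothesis.
* Afeltra and Pinamonti [AP] gave a counterexample on $S^3$, and [AHP] contains an equivariant version. These use the negative mass of the non-embeddable Rossi spheres.

To our knowledge, no counterexample was known in any dimension above 3, and no embeddable one was known at all.

**New results.** Let $V_n$ be the volume of the standard sphere of Webster curvature $c$.

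**Theorem 1.** *Let $n\ge13$. Let $(M^{2n+1},H,J^{(0)})$ be a closed connected strictly pseudoconvex CR manifold with positive CR Yamabe constant that is spherical on a nonempty open set $O$. Every $C^\infty$ neighbourhood of $J^{(0)}$ contains a smooth integrable CR structure $J$ on $H$, equal to $J^{(0)}$ outside $O$, with the following property. For every integer $k\ge1$, equation (1) for $J$ has a sequence of solutions $u_j$ with*
$$\max_M u_j\to\infty,\qquad \operatorname{Vol}(M,u_j^{2/n}\theta)\to kV_n .$$

**Corollary 2.** *For $n\ge13$ there are smooth strongly convex domains in $\mathbb C^{n+1}$, arbitrarily $C^\infty$-close to the ball, whose boundaries have this property and are not CR equivalent to the sphere.*

We do not claim that 13 is optimal.

**Method.** Our scheme resembles the one that Afeltra [A2] applied to prescribed Webster curvature in dimension 3. There, competing terms of the same order are collected in a symmetric matrix. The sign of its least eigenvalue decides whether bubbles can balance, and multi-bubble solutions are detected by Lyapunov–Schmidt reduction and a product formula for the degree. Here the competing terms are the homogeneous components of a polynomial deformation of the Heisenberg hypersurface. The idea of polynomial deformations on shrinking balls comes from [B, BM], and our matrix is a CR counterpart of the Pohozaev form of [KMS]. The main new step is its exact computation in spherical harmonics.

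**Conventions.** In a unitary coframe, $d\theta=i\theta^\alpha\wedge\theta^{\bar\alpha}$, $\Delta_bu=-(u_{\alpha\bar\alpha}+u_{\bar\alpha\alpha})$ and $|\nabla u|^2=2u_\alpha u_{\bar\alpha}$. Integrals use $\theta\wedge d\theta^n$. We fix $\theta$, vary $J$, and write
$$Q_J(u,v)=\int (2+\tfrac2n)\langle\nabla u,\nabla v\rangle_J+R_Juv .$$
The symbol $(a)_j$ is the rising factorial. Throughout, $n\ge13$.

## 2. The second variation

### Bubbles

Write $y=(z,t)\in\mathbb H^n$, $W=|z|^2-it$, $|y|=|W|^{1/2}$ and $\delta_\mu y=(\mu z,\mu^2t)$. The standard structure $J_0$ is spanned by the left-invariant fields $Z_j=\partial_{z_j}+i\bar z_j\partial_t$, and $\theta_0=dt+i\sum(z_jd\bar z_j-\bar z_jdz_j)$. Let $Q_0=Q_{J_0}$, and let $\mathcal D$ be the completion of $C_c^\infty(\mathbb H^n)$ for $Q_0$. The Cayley transform
$$\zeta=(\zeta',\zeta_{n+1})=\Big(\frac{2z}{1+W},\frac{1-W}{1+W}\Big)$$
pulls back the form $i\sum\zeta_jd\bar\zeta_j$ on $S=S^{2n+1}$, which has curvature $c$, to $U^{2/n}\theta_0$, where $U=2^{n/2}|1+W|^{-n}$.

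For $\xi=(y_0,\mu)\in\mathbb H^n\times(0,\infty)$ and a function $h$, put
$$\gamma_\xi(y)=y_0\cdot\delta_\mu y,\qquad U_\xi=\mu^{-n}U\circ\gamma_\xi^{-1},\qquad h_\xi=\mu^{-2}h\circ\gamma_\xi .$$
The linearized equation at $U_\xi$ is given by
$$\mathcal L_\xi(\varphi,\psi)=Q_0(\varphi,\psi)-cm\int U_\xi^{m-1}\varphi\psi .$$
Multiplication by $U$ identifies the Folland–Stein space of $S$ with $\mathcal D$, and turns $\mathcal L_{(0,1)}$ into $(2+\frac2n)(\Delta_b-n)$. On the spherical harmonics $\mathcal H_{p,q}$, the operator $\Delta_b-n$ has eigenvalue
$$D_{pq}=2pq+n(p+q-1).$$
Hence $\mathcal L_\xi$ is Fredholm, and its kernel is spanned by the $2n+2$ parameter derivatives $\partial_aU_\xi$. The embedding $\mathcal D\subset L^2(U^{m-1})$ is compact.

### Deformations

Let $h\in C_c^\infty(\mathbb H^n)$ be real and small. The embedding $(z,t)\mapsto(z,W+h)\in\mathbb C^{n+1}$ induces an integrable CR structure. Its $(0,1)$ fields and a contact form are
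$$\bar Z_j+a_j\partial_t,\qquad \theta_h=\theta_0-2\operatorname{Re}\sum a_jd\bar z_j,\qquad\text{where } a_j=\frac{\bar Z_jh}{i-\partial_th}.$$
We restore the contact distribution by Gray's argument. Let $V_s\in\ker\theta_{sh}$ solve $\iota_{V_s}d\theta_{sh}=-\partial_s\theta_{sh}$ on $\ker\theta_{sh}$. Its flow at time $s$ maps $\ker\theta_0$ to $\ker\theta_{sh}$. Pulling back gives an integrable CR structure $J_{sh}$ on $\ker\theta_0$, equal to $J_0$ outside $\operatorname{supp}h$. The formulas show that $\gamma_\xi^*J_h=J_{h_\xi}$. Put
$$Q_1=\partial_sQ_{J_{sh}}\big|_{s=0},\qquad Q_2=\tfrac12\partial_s^2Q_{J_{sh}}\big|_{s=0}.$$
The coefficients of these forms depend locally on $h$.

Regard $\tilde h=|1+\zeta_{n+1}|^2h$ as a function on $S$, with components $\tilde h_{pq}\in\mathcal H_{p,q}$. Define
$$G(h)=\frac{n}{4(n+1)}\sum_{p,q\ge2}\frac{\beta_{pq}\beta_{qp}}{D_{pq}}\|\tilde h_{pq}\|_{L^2}^2,\qquad \beta_{pq}=q(q-1)(p+n)(p+n+1). \tag{2}$$
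We also write $G(\cdot,\cdot)$ for the associated bilinear form.

**Proposition 3.** *Let $h\in C_c^\infty(\mathbb H^n)$ be real. Then $Q_1(U_\xi,\partial_aU_\xi)=0$. So there is a unique $\varphi_\xi\perp\ker\mathcal L_\xi$ in $\mathcal D$ with $\mathcal L_\xi(\varphi_\xi,\cdot)=-Q_1(U_\xi,\cdot)$. Moreover*
$$\tfrac12Q_2(U_\xi,U_\xi)+Q_1(U_\xi,\varphi_\xi)+\tfrac12\mathcal L_\xi(\varphi_\xi,\varphi_\xi)=-G(h_\xi). \tag{3}$$

*Proof.* By equivariance take $\xi=(0,1)$. We work on $S$ with its standard contact form, and a dot denotes $\partial_s$. By conformal covariance, we must show that $\dot R\perp\mathcal H_{1,0}\oplus\mathcal H_{0,1}$ and that
$$\frac14\int\ddot R-\frac n{4(n+1)}\big\langle\dot R,(\Delta_b-n)^{-1}\dot R\big\rangle=-G(h). \tag{4}$$

*Step 1: variation of the curvature* (compare [ACMY]). Choose unitary admissible coframes with $\dot\theta^\alpha=E_{\bar\alpha\bar\beta}\theta^{\bar\beta}$. Differentiate the structure equation
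$$d\theta^\alpha=\theta^\beta\wedge\omega_\beta{}^\alpha+A_{\bar\alpha\bar\beta}\,\theta\wedge\theta^{\bar\beta}$$
and compare components. With $T$ the Reeb field, this gives
$$\dot A_{\bar\alpha\bar\beta}=E_{\bar\alpha\bar\beta,0},\qquad \dot\omega_\alpha{}^\alpha(Z_{\bar\beta})=E_{\bar\alpha\bar\beta,\alpha},\qquad \dot\omega_\alpha{}^\alpha(T)=A_{\bar\alpha\bar\beta}E_{\alpha\beta}-A_{\alpha\beta}E_{\bar\alpha\bar\beta}.$$
The form $\omega_\alpha{}^\alpha$ is imaginary, and $R\,\theta\wedge d\theta^n=in\,\theta\wedge d\omega_\alpha{}^\alpha\wedge d\theta^{n-1}$. Hence, for every $s$,
$$\dot R=2\operatorname{Re}E_{\bar\alpha\bar\beta,\alpha\beta}+in\,(A_{\bar\alpha\bar\beta}E_{\alpha\beta}-A_{\alpha\beta}E_{\bar\alpha\bar\beta}).$$
The first term integrates to zero, and $A=0$ at $s=0$. So at $s=0$,
$$\dot R=2\operatorname{Re}E_{\bar\alpha\bar\beta,\alpha\beta},\qquad \int\ddot R=2n\operatorname{Re}\int iE_{\bar\alpha\bar\beta,0}E_{\alpha\beta}. \tag{5}$$

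*Step 2: the tensor $E$.* Composing our embeddings with the Cayley transform gives CR embeddings $\Phi_s:(S,J_{sh})\to\mathbb C^{n+1}$ with $\Phi_0=\zeta$. The vectors $\zeta,\zeta_\alpha$ form a unitary basis of $\mathbb C^{n+1}$, with $\zeta_{\alpha\beta}=0$ and $\zeta_{\alpha\bar\beta}=-\delta_{\alpha\beta}\zeta$. Write $\dot\Phi=w\zeta+v^\alpha\zeta_\alpha$. Differentiating the equation $Z_{\bar\beta}\Phi_s=0$ gives
$$(w_{\bar\beta}-v^\beta)\zeta+v^\alpha{}_{,\bar\beta}\,\zeta_\alpha=E_{\bar\alpha\bar\beta}\,\zeta_\alpha .$$
Thus $E_{\bar\alpha\bar\beta}=w_{\bar\alpha\bar\beta}$. The ambient identity $1-|\zeta|^2=4(\operatorname{Re}W-|z|^2)/|1+W|^2$ gives $w+\bar w=-\tilde h$.

*Step 3: diagonalization.* By Schur's lemma, $w\mapsto w_{\bar\alpha\bar\beta\alpha\beta}$ is a scalar on $\mathcal H_{p,q}$. Take $w=\zeta_1^p\bar\zeta_2^q$, where the subscripts now denote coordinates. Then
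$$\sum|w_{\bar\alpha\bar\beta}|^2=q^2(q-1)^2|\zeta_1|^{2p}|\zeta_2|^{2q-4}(1-|\zeta_2|^2)^2,$$
and a beta integral shows that the scalar is $\beta_{pq}$. Also $T=i(p-q)$ on $\mathcal H_{p,q}$, and $\nabla_T$ commutes with horizontal derivatives because the torsion vanishes. Put $w'=w_{pq}$ and $w''=(\bar w)_{pq}$. Then (5), symmetrized in $p,q$, becomes
$$\dot R_{pq}=\beta_{pq}w'+\beta_{qp}w'',\qquad \int\ddot R=-n\sum_{p,q}(p-q)\big(\beta_{pq}\|w'\|^2-\beta_{qp}\|w''\|^2\big).$$
Terms with $p,q\le1$ vanish, which proves the orthogonality. Formula (4) now follows from the two identities
$$\beta_{qp}-\beta_{pq}=(n+1)(p-q)D_{pq},$$
$$(\beta_{qp}-\beta_{pq})\big(\beta_{pq}\|w'\|^2-\beta_{qp}\|w''\|^2\big)+\|\beta_{pq}w'+\beta_{qp}w''\|^2=\beta_{pq}\beta_{qp}\|w'+w''\|^2.\qquad\square$$

### Polynomial deformations

Let $f$ be a real polynomial of weighted degree at most 12, where $t$ has weight 2. Fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Put $\chi_\Lambda=\chi\circ\delta_{1/\Lambda}$.

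**Lemma 4.** *There are $c_0,C>0$, independent of $\Lambda\ge1$, such that $J_{s\chi_\Lambda f}$ is defined for $|s|\Lambda^{10}\le c_0$. Its horizontal cometric $\mathbf a_s$, in the left-invariant frame, and its curvature $R_s$ satisfy*
$$|\partial_s^j\mathbf a_s|+(1+|y|)^2|\partial_s^jR_s|\le C(1+|y|)^{10j},\qquad j=1,2,3 .$$

*Proof.* We may assume $d:=1+|y|\le3\Lambda$. On $B_2$, the functions $d^{-12}(\chi_\Lambda f)\circ\delta_d$ are bounded in every $C^k$, uniformly in $d$ and $\Lambda$. After pulling back by $\delta_d$, the structure is the one defined by $s'$ times this function, where $s'=sd^{10}$ is small. By smooth dependence of flows on parameters, its cometric and curvature on $B_1$ have uniformly bounded $s'$-derivatives. Scaling back proves the lemma. $\square$

Let $\xi$ range over a compact set, and let $Y,Y'$ be any of $U_\xi,\partial_aU_\xi$. Then $|Y|+(1+|y|)|\nabla Y|\le CU_\xi\le C'(1+|y|)^{-2n}$. Since $n>10$,
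$$(1+|y|)^{10}|\nabla Y|,\ (1+|y|)^{9}Y\in L^2,\qquad (1+|y|)^8Y\in L^{(2n+2)/(n+2)}. \tag{6}$$
Let $Q_j^\Lambda$ be the forms for $h=\chi_\Lambda f$. By Lemma 4, (6) and the Sobolev inequality, as $\Lambda\to\infty$,
$$Q_1^\Lambda(Y,\cdot)\to Q_1(Y,\cdot)\ \text{ in }\mathcal D',\qquad Q_2^\Lambda(Y,Y')\to Q_2(Y,Y'),$$
uniformly in $\xi$. From now on $Q_1,Q_2$ denote these limits, which are given by the local formulas with $h=f$. The correctors converge in $\mathcal D$ to the solution $\varphi_\xi\perp\ker\mathcal L_\xi$ of $\mathcal L_\xi(\varphi_\xi,\cdot)=-Q_1(U_\xi,\cdot)$.

**Lemma 5.** *The function $F(\xi)=G(f_\xi)$ is finite and smooth, and*
$$-\partial_aF=Q_2(U_\xi,\partial_aU_\xi)+Q_1(\partial_aU_\xi,\varphi_\xi)-\frac{cm(m-1)}2\int U_\xi^{m-2}\,\partial_aU_\xi\,\varphi_\xi^2. \tag{7}$$

*Proof.* Comparing eigenvalues gives $G(h)\le C\|\nabla\Delta_b\tilde h\|^2_{L^2(S)}$. Let $d\asymp(1+|y|)^{-1}$ be the sub-Riemannian distance to the pole. For $h=(\chi_\Lambda f)_\xi$ we have $|\tilde h|\le Cd^{-8}$ and $|\nabla\Delta_b\tilde h|\le Cd^{-11}$, uniformly in $\Lambda$. Since $22<2n+2$, dominated convergence gives $G((\chi_\Lambda f)_\xi)\to G(f_\xi)<\infty$. So $G$ is a quadratic form on the finite-dimensional space of such polynomials, and $F$ is smooth.

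For $\chi_\Lambda f$ in place of $f$, we get (7) by differentiating (3), whose left side is stationary in $\varphi_\xi$. The right side of (7) converges locally uniformly as $\Lambda\to\infty$, so (7) passes to the limit. $\square$

## 3. The balancing form

The polynomial
$$P(z)=\sum_j|z_j|^4-\frac2{n+1}|z|^4$$
is harmonic of bidegree $(2,2)$. Let $\mathcal V$ be the space of products of $P$ with a real polynomial of degree at most 4 in $(|z|^2,t)$ that is even in $t$. For $f\in\mathcal V$ define
$$Xf=\partial_\mu f_{(0,\mu)}\big|_{\mu=1},\qquad B(f)=G(f,Xf)=\tfrac12\partial_\mu F(0,1).$$
If $f=\sum f_d$, with $f_d$ homogeneous of weight $d+2$, then $B(f)=\frac12\sum(d+d')G(f_d,f_{d'})$. The diagonal terms are positive. A bubble can balance only if the cross terms cancel them.

For integers $r,s\ge0$ set
$$N=n+4,\qquad \eta=\frac2N,\qquad \kappa=3-2\eta,\qquad x=r+s+\eta rs,$$
$$\omega_r=\frac{(3)_r}{(n+2)_r},\qquad w_{rs}=\Big(1+\frac{r+s}N\Big)\omega_r\omega_s .$$
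With $c_r=(r+1)(r+N)$, define a difference operator by
$$(r+s+N)\,\mathcal X\pi=c_r\pi(r+1,s)-c_{r-1}\pi(r-1,s)+c_s\pi(r,s+1)-c_{s-1}\pi(r,s-1).$$

**Proposition 6.** *$G$ is positive definite on $\mathcal V$. For every real polynomial $g(x)$ of degree at most 4 there is $f\in\mathcal V$ with*
$$B(f)=\sum_{r,s\ge0}w_{rs}\,\frac{g\cdot\frac12\mathcal Xg}{x+\kappa}. \tag{8}$$

*Proof.* For $j+k\le4$ let $f_{jk}=P(z)\big(\frac{1+W}2\big)^j\big(\frac{1+\bar W}2\big)^k$. Then $\mathcal V$ consists of the real combinations of the $f_{jk}$ that are symmetric in $j,k$. With $\tau=-\zeta_{n+1}$,
$$\tilde f_{jk}=P(\zeta')(1-\tau)^{-j-1}(1-\bar\tau)^{-k-1},$$
$$Xf_{jk}=2(1+j+k)f_{jk}-jf_{j-1,k}-kf_{j,k-1}. \tag{9}$$

On functions $P(\zeta')\psi(\tau)$, the $L^2(S)$ product is a multiple of the product for the probability measure proportional to $(1-|\tau|^2)^{N-1}dA$ on the unit disc. We use standard facts about the disc polynomials [K],
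$$\Pi_{rs}=\frac{(-1)^{r+s}}{(N)_{r+s}}(1-|\tau|^2)^{1-N}\partial_{\bar\tau}^r\partial_\tau^s(1-|\tau|^2)^{N-1+r+s}.$$
They form an orthogonal basis, $P(\zeta')\Pi_{rs}(\tau)\in\mathcal H_{r+2,s+2}$, and
$$\|\Pi_{rs}\|^2=\frac{N\,r!\,s!}{(r+s+N)(N)_r(N)_s}.$$
In particular only components with $p,q\ge2$ occur, so $G$ is positive definite on $\mathcal V$.

Integration by parts and Gauss's formula for ${}_2F_1(1)$ give
$$\big\langle(1-\tau)^{-j-1}(1-\bar\tau)^{-k-1},\Pi_{rs}\big\rangle=\frac{N!\,\Gamma(N-1-j-k)\,(j+1)_r(k+1)_s}{\Gamma(N+r-k)\,\Gamma(N+s-j)}.$$
To justify this, first replace $\tau$ by $a\tau$ in the singular factor, then let $a\uparrow1$. Up to a constant depending only on $n$, the right side is $\frac{r!s!}{(N)_r(N)_s}\pi_{jk}$, where
$$\pi_{jk}=\frac{\Gamma(N-1-j-k)}{j!\,k!}\prod_{i=1}^j(r+i)(s+N-i)\prod_{i=1}^k(s+i)(r+N-i).$$
Extend $f_{jk}\mapsto\pi_{jk}$ linearly to a map $f\mapsto\pi_f$. Since $D_{r+2,s+2}=N(x+\kappa)$, formula (2) becomes
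$$G(f,f')=C_n\sum_{r,s}w_{rs}\frac{\pi_f\pi_{f'}}{x+\kappa}\qquad(f,f'\in\mathcal V),\quad C_n>0 .$$

Each factor $(r+i)(s+N-i)$ is an affine function of $r(s+N)$ and $s(r+N)$, and likewise with $r,s$ exchanged. So $f\mapsto\pi_f$ maps the real span of the $f_{jk}$ into the polynomials of degree at most 4 in these two quantities. It is injective, since $\pi_f$ determines $\tilde f$, and both spaces have dimension 15. Hence it is bijective. Exchanging $j,k$ exchanges the two quantities, whose sum is $Nx$. Therefore each $g(x)$ equals $\pi_f$ for some $f\in\mathcal V$.

It remains to prove $\pi_{Xf}=\mathcal X\pi_f$. Put $L=N-1-j-k$. The two terms of $(r+s+N)\mathcal X\pi_{jk}/\pi_{jk}$ that shift $r$ are
$$\frac{(r+j+1)(r+N)^2}{r+N-k}-\frac{r^2(r+N-k-1)}{r+j}=N(2r+N)-L\Big(2r+N+k-j+\frac{j^2}{r+j}+\frac{k^2}{r+N-k}\Big).$$
Add the same expression with $(r,j,k)$ replaced by $(s,k,j)$, and divide by $r+s+N$. This gives the identity of rational functions
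$$\frac{\mathcal X\pi_{jk}}{\pi_{jk}}=2(1+j+k)-\frac{Lj^2}{(r+j)(s+N-j)}-\frac{Lk^2}{(s+k)(r+N-k)},$$
which is the image of (9). Multiplying $f$ by a constant gives (8). $\square$

We now make $\mathcal Xg$ explicit. Put
$$\sigma_r=1+\eta r,\qquad\rho_r=\frac{r(r+N)}N,\qquad v=\rho_r\rho_s,\qquad\Theta=1+\eta x+\eta^2x^2-4\eta^2v .$$
Then $\sigma_r^2=1+2\eta\rho_r$ and $\sigma_r\sigma_s=1+\eta x$. Also $c_r-c_{r-1}=N\sigma_r$ and $c_r+c_{r-1}=N(1+2\rho_r)$. A unit shift of $r$ changes $x$ by $\sigma_s$. If we add to each of $\sigma_s,\ 2\rho_r\sigma_s,\ \sigma_s^3,\ 2\rho_r\sigma_s^3$ its image under $r\leftrightarrow s$ and divide by $\sigma_r+\sigma_s$, we get $1,\ x,\ \Theta,\ x+4\eta v$ respectively. So Taylor's formula gives, for $\deg g\le4$,
$$\tfrac12\mathcal Xg=g+(1+x)g'+(1+\eta x)\frac{g''}2+(\Theta+x+4\eta v)\frac{g'''}6+(1+\eta x)\Theta\frac{g''''}{24}. \tag{10}$$
We write the right side as $g_0(x)+v\,g_1(x)$.

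## 4. The balancing form is indefinite

**Proposition 7.** *For every $n\ge13$, $B$ takes a negative value on $\mathcal V$.*

The proof occupies this section. Its decimal numbers are roundings of rational numbers given by the finite formulas (11)–(13).

### Exact moments

Let $\mathbb E$ be the expectation for the weights $w_{rs}/\mathcal Z$, where $\mathcal Z=\sum w_{rs}$. Let $\mathbb E'$ and $\mathbb E''$ be the expectations in $r$ for weights proportional to $\omega_r$ and $\sigma_r\omega_r$. Put
$$\psi_j(r)=\prod_{i=0}^{j-1}(r-i)(r+N+i)=\prod_{i=0}^{j-1}\big(N\rho_r-i(i+N)\big).$$
The series $\sum\omega_r\psi_j$ is a well-poised ${}_3F_2(1)$ with upper parameters $N+2j,\ j+1,\ j+3$. The series $\sum\sigma_r\omega_r\psi_j$ is the corresponding very-well-poised ${}_5F_4(1)$, with remaining parameter $(N+2j+1)/2$. The summation theorems of Dixon and Dougall [Ba, §§3.1, 4.4] give, for $j\le4$,
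$$\mathbb E'\psi_j=j!\,(3)_j\prod_{i=0}^{j-1}\frac{n+4+2i}{n-4-2i},\qquad \mathbb E''\psi_j=j!\,(3)_j\prod_{i=0}^{j-1}\frac{n+5+2i}{n-5-2i}, \tag{11}$$
and
$$\mathcal Z=\frac{(n+1)^2(n+3)}{(n-2)(n-3)(n+4)}.$$
Since $w_{rs}=\frac12(\sigma_r+\sigma_s)\omega_r\omega_s$, we have, for $\iota\in\{0,1\}$,
$$\mathbb E\big[(1+\eta x)^{2j+\iota}v^i\big]=\mathbb E'\big[(1+2\eta\rho)^{j+\iota}\rho^i\big]\;\mathbb E''\big[(1+2\eta\rho)^{j}\rho^i\big]. \tag{12}$$
These formulas determine the moments $e_j=\mathbb Ex^j$ and $\mathbb E[vx^j]$ used below. For example $e_1=6/(n-4)$.

Write $\langle\phi\rangle=\mathbb E[\phi/(x+\kappa)]$ and $\nu_j=\langle x^j\rangle$. By (8), it suffices to find $g$ with
$$\langle gg_0\rangle+\langle vgg_1\rangle<0 .$$
We have the recursion $\nu_{j+1}=e_j-\kappa\nu_j$. Since $x\ge r+s$,
$$\nu_0\le\frac1{11+\kappa}+\frac1{\mathcal Z}\sum_{r+s\le10}w_{rs}\Big(\frac1{x+\kappa}-\frac1{11+\kappa}\Big). \tag{13}$$
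The right side is $0.311176\ldots$ for $n=13$ and $0.313878\ldots$ for $n=14$. Formulas (11)–(13) give the following table.

| $n$ | $e_2$ | $e_3$ | $e_4$ | $e_5$ | upper bound for $\nu_0$ |
|---|---|---|---|---|---|
| 13 | 1.6127451 | 6.033078 | 34.182458 | 286.51856 | 0.31118 |
| 14 | 1.3555556 | 4.629630 | 23.452675 | 171.02280 | 0.31388 |
| 15 | 1.1626794 | 3.674893 | 16.950245 | 110.33207 | 0.31610 |
| 16 | 1.0136364 | 2.996273 | 12.755664 | 75.48921 | 0.31793 |
| 17 | 0.8956044 | 2.496575 | 9.913267 | 54.07939 | 0.31947 |
| 18 | 0.8001998 | 2.117791 | 7.908974 | 40.19634 | 0.32077 |
| 19 | 0.7217391 | 1.823615 | | | |

By the recursion, $\langle gg_0\rangle$ is an affine function of $\nu_0$ with slope $g(-\kappa)g_0(-\kappa)$. This slope is positive in Cases 1 and 2, so inserting the upper bound for $\nu_0$ gives an upper bound for $\langle gg_0\rangle$. Note also that for fixed $r,s$, each of $w_{rs}$, $x$, $v$ is nonincreasing in $n$.

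### Case 1: $n=13$

Take $g=1400-2600x+775x^2-59x^3+x^4$. By (10), with $\eta=2/17$,
$$g_0=-483-(3882-718\eta)x+(2158-173\eta-57\eta^2)x^2-(232-6\eta-4\eta^2-\eta^3)x^3+5x^4,$$
$$g_1=4\eta(1-\eta)(4x-59)-4\eta^2(1+\eta x).$$
Here $e_6=3570.39008$ and $e_7=68849.307$. With $\nu_0$ replaced by $0.31118$, the recursion gives for $\langle x^jg\rangle$, $j=0,\dots,4$, the values
$$244.191,\quad-80.343,\quad-92.291,\quad-15.80,\quad-136.2 .$$
Hence $\langle gg_0\rangle<-7000$.

Next,
$$gg_1\approx1.65x^5-122.2x^4+2730.8x^3-23330x^2+66156x-34375.$$
Comparing coefficients gives $gg_1\le xK(x)$ for $x\ge0$, where
$$K=4x^4-120x^3+2800x^2-23000x+70000=4x^2(x-15)^2+100(19x^2-230x+700)>0 .$$
By (12), the moments $\mathbb E[vx^j]$ for $j=0,\dots,4$ are
$$0.132353,\quad0.618388,\quad3.90503,\quad34.5094,\quad440.90 .$$
So $\langle vgg_1\rangle\le\mathbb E[vK]<3700$, and the total is negative.

### Case 2: $14\le n\le18$

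Take $g=38-67x+18x^2-x^3$. Then
$$g_0=-12-(102-17\eta)x+(51-3\eta-\eta^2)x^2-4x^3,\qquad g_1=-4\eta(1-\eta).$$
For $n=14,\dots,18$, the table gives respectively
$$\langle gg_0\rangle<-2.1,\quad-18,\quad-30,\quad-37,\quad-44 .$$
If $v\ne0$, then $x\ge2$, and since $\kappa\ge25/9$,
$$g+(x+\kappa)(x^2+3)=(18+\kappa)x^2-64x+38+3\kappa>0 .$$
Using $\mathcal Z\ge1$, we get
$$\langle vgg_1\rangle\le4\eta(1-\eta)\sum w_{rs}\,v\,(x^2+3).$$
The right side is nonincreasing in $n$. At $n=14$ we have $\mathcal Z<1.61$, $\mathbb Ev=0.105556$ and $\mathbb E[vx^2]=2.607613$, so it is less than $1.9$. The total is again negative.

### Case 3: $n\ge19$

Take $g=x^2-5x+3$. Then $g_0=3x^2-(8-\eta)x-1$ and $g_1=0$. We bound $gg_0$ according to the value of $r+s$.

* If $r+s=0$, then $gg_0=-3$.
* If $r+s=1$, then $gg_0=6-\eta\le6$.
* If $r+s=2$, then $x\in\{2,2+\eta\}$, and $gg_0\le15$.
* If $r+s\ge3$, then $gg_0\le3(x+3)(x-3)^3$.

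For the last bound, put $a=x-3\ge0$. Then $g=a^2+a-3$ and $0<g_0\le3a^2+11a+3$. The claim is trivial if $g\le0$. Otherwise it follows from
$$3(a+6)a^3-(a^2+a-3)(3a^2+11a+3)=4a^3-5a^2+30a+9>0 .$$

Since $\kappa/(x+\kappa)\le3/(x+3)$, we obtain
$$\frac\kappa3\sum w_{rs}\frac{gg_0}{x+\kappa}\le-1+\frac32\sum_{r+s=1}w_{rs}+3\sum_{r+s=2}w_{rs}+3\sum_{r+s\ge3}w_{rs}(x-3)^3 .$$
Each sum on the right is nonincreasing in $n$. At $n=19$ they are less than $0.2982$, $0.0787$ and $0.099$ respectively. The last is computed as $\mathcal Z\,\mathbb E(x-3)^3$ minus the six terms with $r+s\le2$. So the right side is below $-0.01$ for every $n\ge19$. This proves Proposition 7. $\square$

## 5. A nondegenerate critical point

**Proposition 8.** *There is $f\in\mathcal V$ such that $(0,1)$ is a nondegenerate critical point of $F(\xi)=G(f_\xi)$.*

*Proof.* Both $G$ and the elements of $\mathcal V$ are invariant under rotations of each $z_j$, permutations of the $z_j$, and $(z,t)\mapsto(\bar z,-t)$. So $F$ has these symmetries in $y_0=(z_0,t_0)$. It follows that $\partial_{y_0}F(0,\mu)=0$ for all $\mu$, and that $(0,1)$ is critical exactly when $B(f)=0$. In that case the Hessian is diagonal. It is nondegenerate exactly when the three quadratic forms in $f$
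$$H_1=(\mu\partial_\mu)^2F,\qquad H_2=\partial_{t_0}^2F,\qquad H_3=\Delta_{z_0}F,$$
evaluated at $(0,1)$, are nonzero. Here $\Delta$ is the Euclidean Laplacian. We show that none of them is a multiple of $B$.

For $f$ homogeneous of weight $d+2$, we have $H_1(f)=4d\,B(f)\neq0$. The ratio depends on $d$, which settles $H_1$.

Next, if $h(z)$ has bidegree $(2,1)$, then $\tilde h$ is a sum of holomorphic functions times the $\bar\zeta_j$. So it has only components with $q\le1$. By this and its conjugate, the real first derivatives $\partial_lP$ lie in the null space of $G$. For $f$ independent of $t$,
$$H_3(f)=2\sum_lG(\partial_lf)+2G(f,\Delta f).$$
Thus $H_2(P)=H_3(P)=0<B(P)$, and it suffices to show that $H_2$ and $H_3$ are not identically zero. As functions of $a\in\mathbb R$,
$$H_2\big(P(a+t^2)\big)=4aG(P)+\text{const},\qquad H_3\big(P(a+|z|^2)\big)=8(n+4)aG(P)+\text{const}.$$
Both are nonconstant, as required.

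Finally, $B=6G$ is positive definite on the plane spanned by $P|z|^4$ and $Pt^2$. By Proposition 7, $B$ is therefore indefinite of rank at least 3. Such a form is irreducible, and its real zeros are Zariski dense in its complex zero set. If $H_1H_2H_3$ vanished on all real zeros of $B$, then $B$ would divide some $H_i$. We have just excluded this. $\square$

Fix this $f$. Fix also a small closed ball $\mathcal K$ centred at $(0,1)$ that contains no other critical point of $F$.

## 6. Construction of solutions

Let $(M,J,\theta)$ have positive CR Yamabe constant, so that $Q_J$ is an inner product on the Folland–Stein space $S^1(M)$. Suppose that an open subset of $M$ is identified with an open subset of $(\mathbb H^n,J_0,\theta_0)$. Fix $k$ disjoint closed balls $\bar B_{8\varrho}(y_i)$ in it. For small $\lambda>0$ put
$$\varepsilon=\lambda^{11},\qquad\Lambda=\varrho/\lambda,\qquad\gamma_i=\gamma_{(y_i,\lambda)} .$$
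Define $J_\lambda$ to be $(\gamma_i)_*J_{\varepsilon\chi_\Lambda f}$ on the $i$-th ball and $J$ elsewhere. Up to translation, its graph function on each ball is $\lambda^{13}\chi_\varrho\cdot(f\circ\delta_{1/\lambda})$. This is $O(\lambda)$ in every $C^l$, because $f$ has weighted degree at most 12. Hence $J_\lambda\to J$ in $C^\infty$. Note that
$$\varepsilon\Lambda^{10}\to0,\qquad\lambda^n=o(\varepsilon). \tag{14}$$

**Proposition 9.** *For all small $\lambda$ the following holds. If $J'$ is a smooth strictly pseudoconvex CR structure on $H$ with $\|Q_{J'}-Q_{J_\lambda}\|\le\varepsilon^3$, then (1) for $J'$ has a solution $u$ with*
$$\max u\ge C^{-1}\lambda^{-n},\qquad\int u^{m+1}=kV_n+o(1),$$
*uniformly in $J'$. The operator norm may be taken with respect to any fixed norm defining the topology of $S^1(M)$.*

*Proof.* Write $Q=Q_{J'}$, so that $\|Q-Q_J\|\to0$. For $Y$ on $\mathbb H^n$ and $\varphi\in S^1(M)$, put
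$$E_iY=\lambda^{-n}(\chi_{2\Lambda}Y)\circ\gamma_i^{-1},\qquad\varphi^{(i)}=\lambda^n\chi_{4\Lambda}\cdot(\varphi\circ\gamma_i).$$
Then $\|\varphi^{(i)}\|_{\mathcal D}\le C\|\varphi\|$. For $(\xi_1,\dots,\xi_k)\in\mathcal K^k$ set
$$\Psi=\sum_iE_iU_{\xi_i},\qquad Y_{ia}=E_i\partial_aU_{\xi_i},\qquad\mathcal N=\operatorname{span}\{Y_{ia}\}.$$
The summands of $\Psi$ have disjoint supports, and $|Y_{ia}|\le C\Psi$. The Gram matrix of the $Y_{ia}$ and its inverse are bounded. All estimates below are uniform in the $\xi_i$ and in $J'$.

*Step 1: errors.* Define
$$e(\psi)=Q_J(\Psi,\psi)-c\int\Psi^m\psi,\qquad\mathcal L(\varphi,\psi)=Q_J(\varphi,\psi)-cm\int\Psi^{m-1}\varphi\psi .$$
The functionals $e$ and $\mathcal L(Y_{ia},\cdot)$ come only from the cutoffs. They are supported in fixed annuli, where $\Psi$, $Y_{ia}$ and their derivatives are $O(\lambda^n)$. Hence
$$\|e\|+\|\mathcal L(Y_{ia},\cdot)\|=O(\lambda^n),\qquad e(Y_{ia})=O(\lambda^{2n}). \tag{15}$$
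Let $Y,Y'$ be any of $U_{\xi_i},\partial_aU_{\xi_i}$. Taylor's formula, Lemma 4 and (6) give
$$\begin{aligned}(Q-Q_J)(E_iY,\psi)&=\varepsilon Q_1^\Lambda(Y,\psi^{(i)})+o(\varepsilon)\|\psi\|,\\ (Q-Q_J)(E_iY,E_iY')&=\varepsilon Q_1^\Lambda(Y,Y')+\varepsilon^2Q_2^\Lambda(Y,Y')+o(\varepsilon^2).\end{aligned} \tag{16}$$
Indeed, each Taylor remainder contains one extra factor $\varepsilon(1+|y|)^{10}\le C\varepsilon\Lambda^{10}$, which tends to zero by (14).

*Step 2: $\mathcal L$ has a uniformly bounded inverse on $\mathcal N^\perp$.* Suppose not. Since $\mathcal L$ is symmetric, along a sequence $\lambda\to0$ there are unit vectors $\varphi\in\mathcal N^\perp$ with $\mathcal L(\varphi,\cdot)\to0$ on $\mathcal N^\perp$. By (15), this convergence holds on all of $S^1(M)$.

Pass to a subsequence along which each $\xi_i$ converges and each $\varphi^{(i)}$ converges weakly. Each weak limit lies in the kernel of the limiting $\mathcal L_{\xi_i}$ and is orthogonal to it, so it is zero. The compact embedding gives $\int\Psi^{m-1}\varphi^2\to0$. Then $Q_J(\varphi,\varphi)\to0$, a contradiction.

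*Step 3: reduction.* Put $\mathcal R(\varphi)=(\Psi+\varphi)_+^m-\Psi^m-m\Psi^{m-1}\varphi$. The weak equation for $\Psi+\varphi$ says that the functional
$$\mathcal F(\psi)=e(\psi)+\mathcal L(\varphi,\psi)+(Q-Q_J)(\Psi+\varphi,\psi)-c\int\mathcal R(\varphi)\psi$$
vanishes. At $\varphi=0$ its norm is $O(\varepsilon)$. The Sobolev inequality gives, in the dual norm,
$$\|\mathcal R(\varphi)-\mathcal R(\varphi')\|\le C(\|\varphi\|+\|\varphi'\|)^{m-1}\|\varphi-\varphi'\|.$$
By Step 2 and the contraction principle, there is $\varphi\in\mathcal N^\perp$ with $\|\varphi\|\le C\varepsilon$ and $\mathcal F=0$ on $\mathcal N^\perp$. It depends continuously on $(\xi_i)$.

*Step 4: the balancing equations.* We claim that
$$\varepsilon^{-2}\mathcal F(Y_{ia})=-\partial_aF(\xi_i)+o(1). \tag{17}$$
By (14)–(16) and the identity $Q_1^\Lambda(U_\xi,\partial_aU_\xi)=0$,
$$\mathcal F(Y_{ia})=\varepsilon^2Q_2^\Lambda(U_{\xi_i},\partial_aU_{\xi_i})+\varepsilon Q_1^\Lambda(\partial_aU_{\xi_i},\varphi^{(i)})-c\int\mathcal R(\varphi)Y_{ia}+o(\varepsilon^2). \tag{18}$$
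For real $b$ we have $|(1+b)_+^m-1-mb|\le Cb^2$. Therefore
$$|\mathcal R(\varphi)Y_{ia}|\le C\Psi^{m-1}\varphi^2. \tag{19}$$
So $\mathcal F(Y_{ia})=O(\varepsilon^2)$, and hence $\|\mathcal F\|=O(\varepsilon^2)$.

It suffices to prove (17) along sequences with $\lambda\to0$, $\xi_i\to\xi$ and $\varphi^{(i)}/\varepsilon\rightharpoonup\hat\varphi$ in $\mathcal D$. Test $\mathcal F/\varepsilon$ with $E_i\psi$, where $\psi\in C_c^\infty(\mathbb H^n)$. In the limit,
$$\mathcal L_\xi(\hat\varphi,\psi)+Q_1(U_\xi,\psi)=0 .$$
Also $\hat\varphi\perp\ker\mathcal L_\xi$, so $\hat\varphi=\varphi_\xi$. The convergence is strong in $L^2(U^{m-1})$ and, along a subsequence, holds almost everywhere. By (19) and generalized dominated convergence,
$$\varepsilon^{-2}\int\mathcal R(\varphi)Y_{ia}\to\frac{m(m-1)}2\int U_\xi^{m-2}\,\partial_aU_\xi\,\varphi_\xi^2 .$$
Now (18) and (7) give (17).

*Step 5: degree.* The map $(\xi_i)\mapsto(-\nabla F(\xi_i))_i$ has a single zero in $\mathcal K^k$, and it is interior and nondegenerate. So the map has Brouwer degree $\pm1$. By (17), for small $\lambda$ there is a point of $\mathcal K^k$ where every $\mathcal F(Y_{ia})$ vanishes.

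At this point $u=\Psi+\varphi$ satisfies $Q(u,\psi)=c\int u_+^m\psi$ for all $\psi$. Testing with the negative part of $u$ gives $u\ge0$, since $Q$ is coercive. A nonzero nonnegative weak solution is smooth and positive [JL1, §5].

Since $\|\varphi\|\to0$, we have $\int u^{m+1}\to kV_n$. For the same reason $\int_{B_\lambda(y_1)}u^{m+1}$ is bounded below, which gives $\max u\ge C^{-1}\lambda^{-n}$. $\square$

### Proof of Theorem 1

The statement does not depend on the choice of $\theta$. After shrinking $O$, we may therefore identify $(O,J^{(0)},\theta)$ with an open subset of $(\mathbb H^n,J_0,\theta_0)$. Choose disjoint open balls $O_1,O_2,\dots$ inside a compact subset of $O$. Choose a sequence $(k_j)$ in which every positive integer occurs infinitely often. Fix a norm on $S^1(M)$, an integer $l\ge2$ and a small $\delta>0$.

Given $J^{(j-1)}$, apply Proposition 9 with $k_j$ balls inside $O_j$. Let $J^{(j)}$ be the resulting structure $J_{\lambda_j}$, and put $\varepsilon_j=\lambda_j^{11}$. Take $\lambda_j$ so small that:

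1. $\|J^{(j)}-J^{(j-1)}\|_{C^{l+j}}\le2^{-j}\delta$, and the same bound holds for the added graph function $h_j$;
2. $\|Q_{J^{(j)}}-Q_{J^{(j-1)}}\|\le2^{-j}\min(\delta,\varepsilon_1^3,\dots,\varepsilon_{j-1}^3)$;
3. the solutions given by Proposition 9 have maximum at least $j$ and volume within $1/j$ of $k_jV_n$.

For small $\delta$ every $Q_{J^{(j)}}$ is coercive, so the induction continues. The structures converge in $C^\infty$ to an integrable strictly pseudoconvex structure $J$ with $\|J-J^{(0)}\|_{C^l}\le\delta$. By condition 2, $\|Q_J-Q_{J^{(j)}}\|\le\varepsilon_j^3$ for every $j$. So Proposition 9 applies at every stage with $J'=J$, and condition 3 gives the required solutions. $\square$

### Proof of Corollary 2

Apply the construction to the standard sphere in Cayley coordinates. Then $J=J_h$, where $h=\sum h_j$ is smooth, compactly supported and as small as we wish in $C^\infty$. So $(S,J)$ is CR equivalent to the closure of the Cayley image of $\{\operatorname{Re}W=|z|^2+h\}$. This hypersurface is a $C^\infty$-small perturbation of the unit sphere, so it bounds a strongly convex domain.

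On the standard sphere, every solution of (1) has volume $V_n$, by the classification of Jerison and Lee [JL2]. Our solutions have unbounded volume. Hence $J$ is not equivalent to the standard structure. $\square$
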